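\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\overline{W}}
\newcommand{\Wf}{\overline{W}_{\rm fg}}
\newcommand{\Sin}{\Sigma_{\rm in}}
\newcommand{\Sout}{\Sigma_{\rm out}}

\begin{document}
\title{Euler products and the torsion of gradient flows of closed 1-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the torsion attached to a transverse gradient of a closed 1-form is an Euler product over the closed orbits, already in $K_1$ of the Novikov ring. For manifolds of dimension $n\geq4$ we determine exactly which torsions occur. It follows that Novikov's exponential growth conjecture, in its original form for all smooth transverse gradients, fails in every dimension $n\geq4$. We prove that it holds for $n\leq3$.
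\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed connected smooth $n$-manifold with fundamental group $G$, and let $\omega$ be a Morse form on $M$, that is, a closed 1-form with nondegenerate zeros. Its periods give a homomorphism $\xi:G\to\R$, which we assume to be nonzero. We call $\ell=-\xi$ the \emph{depth}. The Novikov ring $\Lambda=\widehat{\Z G}_\xi$ consists of the series $\sum\lambda(g)g$ with only finitely many terms below any given depth. The units $1-a$ with $a$ supported in positive depth define a subgroup $\W$ of $K_1(\Lambda)/\langle\pm g\rangle$. We write $\tau(u)$ for the class of a unit $u$.

Let $v$ be the gradient of $\omega$ for some Riemannian metric, and assume that $v$ is \emph{transverse}: the stable and unstable manifolds of its zeros meet transversely. Then the Novikov complex $C_\ast(\omega,v)$ is defined. Intersecting the simplices of a triangulation in general position with the unstable manifolds gives a chain homotopy equivalence
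\[\varphi(v):\Lambda\otimes_{\Z G}C^\Delta_\ast(\tilde M)\to C_\ast(\omega,v).\]
Let $\Gamma$ be the set of conjugacy classes of $G$. Let $\widehat{\Q\Gamma}{}^-_\xi$ be the group of rational series in the classes of positive depth, with the same finiteness condition as for $\Lambda$, and $\widehat{\Z\Gamma}{}^-_\xi$ the subgroup of integral series. The \emph{eta function} $\eta(-v)\in\widehat{\Q\Gamma}{}^-_\xi$ assigns to $\gamma$ the Fuller index \cite{fuller} of the closed orbits of $-v$ in the class $\gamma$. Sch\"utz \cite[Th.1.1, \S5]{sch2} refines it to a zeta function $\zeta(-v)$ in a completed Hochschild homology group. He proves that $\tau(\varphi(v))\in\W$ and
\begin{equation}\label{schuetz}
\mathfrak{DT}(\tau(\varphi(v)))=\zeta(-v),\qquad\mathfrak{L}(\tau(\varphi(v)))=\eta(-v).
\end{equation}
Here $\mathfrak{DT}$ is a Dennis trace and $\mathfrak L$ is a logarithm which factors through it.

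Two questions remain: how much of the torsion is lost in the trace, and which torsions occur? To state the answers, choose representatives $g_\gamma\in\gamma$ and a total order on $\Gamma$, and put
\[E(\nu)=\tau\Big(\prod_\gamma(1-g_\gamma)^{-\nu(\gamma)}\Big),\qquad\Psi(\nu)=\sum_\gamma\nu(\gamma)\sum_{m\geq1}\frac{\gamma^m}{m}.\]
The map $E$ is defined on $\widehat{\Z\Gamma}{}^-_\xi$. The map $\Psi$ is an automorphism of $\widehat{\Q\Gamma}{}^-_\xi$, because $\Psi-{\rm id}$ at least doubles the minimal depth of a series. So $\nu(-v)=\Psi^{-1}(\eta(-v))$ is computed recursively from the closed orbits. Let $\Wf\subset\W$ be the subgroup of those $\tau(1-a)$ for which $a$ is supported in a semigroup generated by finitely many elements of positive depth. Finally, a series $\lambda$ over $G$ or $\Gamma$ has \emph{exponential growth} if
\[|\lambda|_s=\sum_g|\lambda(g)|e^{-s\ell(g)}\]
is finite for large $s$.

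\begin{theo}\label{main}
Let $M^n$ be a closed connected smooth manifold and $\xi:G\to\R$ a nonzero homomorphism. Let $(\omega,v)$ range over the Morse forms in the class $\xi$ and their transverse gradients.
\begin{enumerate}
\item The map $E:\widehat{\Z\Gamma}{}^-_\xi\to\W$ is an isomorphism, independent of the choices, and $\mathfrak L$ and $\mathfrak{DT}$ are injective. For every $(\omega,v)$ the series $\nu(-v)$ is integral and
\[\tau(\varphi(v))=E(\nu(-v))\in\Wf.\]
\item If $n\geq4$, every element of $\Wf$ equals $\tau(\varphi(v))$ for some $(\omega,v)$ whose closed orbits are all nondegenerate.
\item If $n\leq3$, then for every $(\omega,v)$ the eta function and the incidence coefficients of $C_\ast(\omega,v)$ have exponential growth. In particular some elements of $\Wf$ do not occur.
\end{enumerate}
\end{theo}

For nondegenerate closed orbits, (1) expresses the torsion as a product with one factor for each prime orbit, see Proposition \ref{euler}. It also shows that $\eta(-v)$ determines $\zeta(-v)$, which answers the question at the end of \cite{sch2}.

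If $\xi(G)=\Z$, then $\omega$ is the differential of a circle valued map. The homomorphism $g\mapsto t^{\ell(g)}$ gives the classical Novikov complex over $\Z((t))$ and the Lefschetz zeta function $\zeta_L=\exp\sum_\gamma\eta(-v)(\gamma)t^{\ell(\gamma)}$.

\begin{coro}\label{circle}
Assume that $\xi(G)=\Z$.
\begin{enumerate}
\item If $n\geq4$, every series in $1+t\Z[[t]]$ is the Lefschetz zeta function of some $(\omega,v)$ with nondegenerate closed orbits. If moreover $H_\ast(M;\Q((t)))=0$, as for $S^1\times S^{n-1}$, then some $(\omega,v)$ has an incidence coefficient with radius of convergence zero.
\item If $n\leq3$, then $\zeta_L$ and the incidence coefficients in $\Z((t))$ of every $(\omega,v)$ extend to meromorphic functions on the open unit disc.
\end{enumerate}
\end{coro}

Formula (\ref{schuetz}), which our proof uses, extends work of Hutchings and Lee \cite{hutlee,hutchi}, Pajitnov \cite{pajitn} and Sch\"utz \cite{sch1}. Later, Sch\"utz \cite{sch4} defined zeta functions for more general zero sets. For circle valued maps with nondegenerate closed orbits, Kitayama \cite{kita} defined the product over prime orbits in the Hausdorff quotient of the abelianized unit group of $\Lambda$, and compared it with torsion over skew fields. The Witt vectors of Dotto, Krause, Nikolaus and Patchkoria \cite{dknp} are also a Hausdorff quotient, and their ghost map corresponds to $\mathfrak L$. What is new in Theorem \ref{main}(1) is that no such quotient is needed.

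The closest predecessor of (2) is Sch\"utz \cite[Th.1.3]{sch3}. There a prescribed torsion is realized approximately, for $n\geq6$ and under a controlled 1-connectivity condition on $\xi$. That statement follows from (2) by truncating the given series.

Novikov's conjecture originally asserted exponential growth of the incidence coefficients for every transverse gradient; see \cite[Ch.1]{pajiov} for its history and for the later generic and analytic versions. Pajitnov \cite{pajiov} proved it for a $C^0$-open and dense set of gradients. Burghelea and Haller \cite[Conj.1]{burhal} state it for vector fields with nondegenerate closed orbits, and add the corresponding conjecture for the count of closed orbits. Corollary \ref{circle}(1) disproves the original conjecture and both parts of theirs.

For (2) we use a critical point of index 2 with whole arcs of homoclinic orbits. That a homoclinic bifurcation changes the zeta function is due to Hutchings \cite{hutchi}. Laudenbach and Moraga Ferr\'andiz \cite{laumor} showed that perturbing a homoclinic orbit can produce one of twice the depth. An arc of homoclinic orbits allows an arbitrarily large change under an arbitrarily small perturbation. We iterate this in the spirit of Kaloshin's construction of rapidly growing numbers of periodic points \cite{kalosh}, but we prescribe the algebraic counts. For (3) we compute the Novikov complex from the linking of one-dimensional separatrices, in analogy with the kneading determinant of Milnor and Thurston \cite{milthu}.

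\section{Witt vectors in $K_1$ of a Novikov ring}\label{algebra}
For $r>0$ let $I_r\subset\Lambda$ be the set of series supported in depth $\geq r$, and let $U=\bigcup_{r>0}(1+I_r)$, so that $\W=\tau(U)$. Each $1+I_r$ is a normal subgroup of $U$. An ordered product of elements of $U$ converges if, for each $r$, almost all factors lie in $1+I_r$. We write $P(\nu)=\prod_\gamma(1-g_\gamma)^{-\nu(\gamma)}$.

By the definitions in \cite[\S4, \S7]{sch2}, if an invertible matrix $T$ represents an element of $\W$ and $\ell(\gamma)>0$, then
\begin{equation}\label{logformula}
\mathfrak L(\tau(T))(\gamma)=\frac1{\ell(\gamma)}\sum_{i,j}\ \sum_{gh\in\gamma}(T^{-1})_{ij}(g)\,T_{ji}(h)\,\ell(h).
\end{equation}
The units $\pm g$ do not contribute, and the other coefficients of $\mathfrak L$ are zero. In particular $\mathfrak L(\tau(1\mp g))=-\sum_m(\pm1)^m\{g^m\}/m$, where $\{g\}$ is the conjugacy class of $g$.

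For a semigroup $S$ of elements of positive depth, let $\Gamma_S$ be the set of conjugacy classes meeting $S$. If $a$ is supported in $S$, then by (\ref{logformula}) the series $\mathfrak L(\tau(1-a))$ is supported in $\Gamma_S$. Taking $S=\{\ell\geq r\}$ shows that $\mathfrak L\circ\tau$ turns convergent products into sums. Hence
\begin{equation}\label{LE}
\mathfrak L\circ E=\Psi.
\end{equation}
The next lemma adapts the argument, going back to Serre, that a finitely generated pro-$p$ group has closed commutator subgroup \cite[Ch.1]{ddms}. We write $[x,u]=xux^{-1}u^{-1}$.

\begin{lem}\label{serre}
Let $x_1,\ldots,x_k$ generate $G$. Every $u\in U$ has the form
\[u=[x_1,u_1]\cdots[x_k,u_k]\,P(\nu)\]
with $u_i\in U$ and $\nu\in\widehat{\Z\Gamma}{}^-_\xi$.
\end{lem}
\begin{proof}
Let $u\in1+I_r$. We solve the equation modulo $I_{mr}$ by induction on $m$, with $u_i\in1+I_r$ and $\nu$ supported in depth $\geq r$. For $m=1$ take $u_i=1$ and $\nu=0$.

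Given a solution modulo $I_{mr}$, the left side minus the right side is congruent modulo $I_{(m+1)r}$ to a finite sum $b\in I_{mr}$. Writing $h$ as a word in the generators expresses $hgh^{-1}-g$ as a sum of terms $\pm(x_ig'x_i^{-1}-g')$ with $g'$ conjugate to $g$. Conjugation preserves depth, so
\[b=\sum_\gamma\mu(\gamma)g_\gamma+\sum_{i=1}^k(x_ib_ix_i^{-1}-b_i),\]
where the $b_i$ and $\mu$ are finite integral sums supported in depth $\geq mr$. Since $I_rI_{mr}+I_{mr}I_r\subset I_{(m+1)r}$, we have modulo $I_{(m+1)r}$
\begin{align*}
[x_i,u_i+b_i]&\equiv[x_i,u_i]+x_ib_ix_i^{-1}-b_i,\\
P(\nu+\mu)&\equiv P(\nu)+\sum_\gamma\mu(\gamma)g_\gamma,
\end{align*}
and the corrections add up in the product. So $u_i+b_i$ and $\nu+\mu$ give a solution modulo $I_{(m+1)r}$. These solutions converge. The number of commutators is fixed, so the equation holds in the limit.
\end{proof}

\begin{prop}\label{iso}
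The maps $\mathfrak L$ and $\mathfrak{DT}$ are injective on $\W$, and $E$ is an isomorphism which does not depend on the order or on the representatives.
\end{prop}
\begin{proof}
Commutators vanish in $K_1$, so $E$ is onto by Lemma \ref{serre}. As $\Psi$ is injective, (\ref{LE}) shows that $E$ is bijective and $\mathfrak L$ is injective. Then $E=\mathfrak L^{-1}\circ\Psi$ is additive and independent of the choices. Finally, $\mathfrak L$ factors through $\mathfrak{DT}$.
\end{proof}

\begin{lem}\label{support}
Let $S$ be a semigroup of elements of positive depth. An element $\tau_0\in\W$ equals $\tau(1-a)$ for some $a$ supported in $S$ if and only if $\mathfrak L(\tau_0)$ is supported in $\Gamma_S$.
\end{lem}
\begin{proof}
One direction was noted above. Let $\tau_0=E(\nu)$ with $\Psi(\nu)$ supported in $\Gamma_S$. Since $\Gamma_S$ is closed under powers, a class of least depth in ${\rm supp}\,\nu-\Gamma_S$ would occur in $\Psi(\nu)$. So $\nu$ is supported in $\Gamma_S$, and we can take the representatives $g_\gamma$ in $S$.
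\end{proof}

\section{Proof of the main theorem, Part 1}
Fix a Riemannian metric on $M$ and a primitive $\tilde f$ of $\omega$ on $\tilde M$, so that $\tilde f(gx)=\tilde f(x)-\ell(g)$. We call $\tilde f$ the height.

\begin{lem}\label{diameter}
There is a constant $C$ such that a piece of trajectory in $\tilde M$ along which the height drops by $d$ has diameter at most $C(1+d)$.
\end{lem}
\begin{proof}
Choose disjoint small closed balls around the critical points. Outside them $\omega(v)\geq c|v|$ for some $c>0$, so the part of the piece outside the lifted balls has length at most $d/c$. Distinct lifted balls are at least some $c'>0$ apart, so the piece meets at most $1+d/(cc')$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By Proposition \ref{iso}, $\tau(\varphi(v))=E(\nu)$ for an integral $\nu$. Formulas (\ref{schuetz}) and (\ref{LE}) give $\Psi(\nu)=\eta(-v)$, so $\nu=\nu(-v)$. By Lemma \ref{support} it remains to find a finitely generated semigroup $S$ of elements of positive depth such that $\Gamma_S$ contains the class of every closed orbit.

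Choose a compact $K\subset\tilde M$ with $GK=\tilde M$, and $D>0$ with $|\tilde f|\leq D$ on $K$. Lift a closed orbit to a path from $y_0\in K$ to $gy_0$; then $\ell(g)>0$. By Lemma \ref{diameter} only finitely many $g$ with $\ell(g)<3D$ arise. If $\ell(g)\geq3D$, cut the path at points $y_0,\ldots,y_m=gy_0$ so that each piece drops by an amount in $[3D,6D]$. Choose $h_j$ with $y_j\in h_jK$, $h_0=1$ and $h_m=g$. The elements $h_{j-1}^{-1}h_j$ have depth at least $D$ and product $g$. By Lemma \ref{diameter} they lie in a fixed finite set.
\end{proof}

\begin{prop}\label{euler}
Assume that $v$ is transverse and that all closed orbits of $-v$, including the multiple ones, are nondegenerate. For a prime closed orbit $o$ let $g_o\in G$ represent its class, and let $a(o)$ and $b(o)$ be the numbers of real eigenvalues of its linearized Poincar\'e map in $(1,\infty)$ and $(-\infty,-1)$. Then, for any order of the factors,
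\[\tau(\varphi(v))=\tau\Big(\prod_{o\ {\rm prime}}\big(1-(-1)^{b(o)}g_o\big)^{-(-1)^{a(o)+b(o)}}\Big).\]
\end{prop}
\begin{proof}
There are finitely many closed orbits below any depth \cite[\S5]{sch2}, so the product converges. The $m$-fold cover of $o$ has Fuller index $(-1)^{a(o)+b(o)}(-1)^{mb(o)}/m$. This is the coefficient of $\{g_o^m\}$ in $\mathfrak L$ of the factor belonging to $o$. So $\mathfrak L$ maps both sides to $\eta(-v)$, and $\mathfrak L$ is injective.
\end{proof}

\section{Bands of homoclinic orbits}\label{bands}
In this section and the next, $n\geq4$ and $S$ is the semigroup generated by elements $s_1,\ldots,s_k$ of positive depth. It has finitely many elements below any depth. We first construct $X=-v$ near a compact subset $N\subset M$.

Take coordinates $(z,w)\in\R^{n-2}\times\C$ centred at the base point $p$, and let $X_0$ be the field $\dot z=-z$, $\dot w=w$ near $B=\{|z|\leq1,|w|\leq1\}$. Put
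\begin{align*}
\Sin&=\{|z|=1,\ |w|<1\},&\Sin^0&=\Sin\cap\{w=0\}\cong S^{n-3},\\
\Sout&=\{|z|<1,\ |w|=1\},&\Sout^0&=\Sout\cap\{z=0\}\cong S^1.
\end{align*}
For $\phi\in S^{n-3}$, $\theta\in S^1$ and $0<r<1$, the flow crosses $B$ in time $-\log r$ by
\begin{equation}\label{passage}
(\phi,r\theta)\longmapsto(r\phi,\theta).
\end{equation}

Write $z=(z',z'')\in\C\times\R^{n-4}$. Choose disjoint arcs $\theta_j:[-1,1]\to S^1\cap\{{\rm Re}\,w<0\}$, and disjoint embeddings $\phi_j$ of $[-1,1]\times\{|z''|\leq\frac14\}$ into $S^{n-3}\cap\{{\rm Re}\,z'>0\}$, for $j=1,\ldots,k$. Let $\sigma:[-1,1]\to[0,\frac14]$ be smooth with zero set $[-\frac12,\frac12]$. On $D_j=\{(z,\theta_j(s)):|z'|,|z''|\leq\frac14\}$ define
\[T_j(z,\theta_j(s))=(\phi_j(s,z''),\,z'+\sigma(s))\in\Sin.\]
Join $D_j$ to $T_j(D_j)$ outside $B$ by disjoint embedded 1-handles $H_j\cong D_j\times[0,1]$ representing $s_j$, attached by the identity and by $T_j$. This is possible once the orientation of $\phi_j$ is chosen according to whether $s_j$ preserves orientation. Let $N=B\cup H_1\cup\ldots\cup H_k$. Extend $X_0$ to a neighbourhood of $N$ so that its trajectories in $H_j$ are the lines $\{x\}\times[0,1]$.

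Let $q=\delta(|z|^2-|w|^2)$ with $0<2\delta<\min\ell(s_j)$. On $H_j$ we can interpolate from $q$ to $q-\ell(s_j)$ by a function with negative derivative along $X_0$. This gives a closed form $\omega_0$ near $N$ which equals $dq$ near $B$ and has $\omega_0(X_0)<0$ on $N-\{p\}$. Its periods agree with $\xi$, so it extends to a closed form on $M$ in the class $\xi$.

Consider an orbit of $X_0$, other than $p$, which stays in $N$ for all times. It enters a handle at some $(z,\theta_j(s))$. Either $z=0$, or it came from a handle and ${\rm Re}\,z'>0$. So it returns to $B$ with ${\rm Re}\,w\geq0$, and then leaves $N$ unless $w=0$. Hence $z=0$ and $|s|\leq\frac12$. In particular, all orbits contained in $N$ lie in its interior.

Let $\mathcal X$ be the set of smooth vector fields $X$ near $N$ which agree with $X_0$ off the interiors of the handles and satisfy three conditions: $\omega_0(X)<0$ on $N-\{p\}$; the last coordinate of each handle has positive derivative along $X$; and every orbit contained in $N$ lies in its interior. These conditions are open. So $\mathcal X$, with the $C^\infty$-topology, is an open subset of an affine Fr\'echet space, and it admits a complete metric.

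For $X\in\mathcal X$, \emph{closed and homoclinic orbits are understood to be contained in $N$}. They alternate between $B$ and the handles. So a closed orbit has a class in $\Gamma_S$, and a homoclinic orbit has a class in $S$. A homoclinic orbit meets each of $\Sout^0$ and $\Sin^0$ exactly once.

\begin{lem}\label{compact}
Let $X_i\to X$ in $\mathcal X$ and let $o_i$ be an orbit of $X_i$ of depth at most $L$. Assume that the $o_i$ are homoclinic, or that they are closed with periods tending to infinity. Then a subsequence converges to a concatenation of homoclinic orbits of $X$ of total depth at most $L$.
\end{lem}
\begin{proof}
The number and the duration of the handle crossings of $o_i$ are bounded. Pass to a subsequence with a constant sequence of handles, for which all entry and exit points converge. A passage (\ref{passage}) converges to a passage of $X$, unless $r\to0$, in which case it breaks at $p$. If the periods tend to infinity, some passage breaks.
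\end{proof}

Hence the set $\mathcal X_L$ of fields without homoclinic orbits of depth $\leq L$ is open, and on it the periods of closed orbits of depth $\leq L$ are locally bounded. For $X\in\mathcal X_L$ and $0<\ell(\gamma)\leq L$, the closed orbits in the class $\gamma$ therefore form an isolated compact set. Its Fuller index $\eta_X(\gamma)$ is locally constant in $X$, by homotopy invariance \cite{fuller}.

We perturb $X$ by perturbing holonomy. Let $h$ be a diffeomorphism close to the identity with support in the interior of the $D_j$, or of the $T_j(D_j)$. Suspending an isotopy from the identity to $h$ in an adjacent thin flow box gives a nearby field in $\mathcal X$, whose holonomy is composed with $h$. Orbits which miss the support of the isotopy are not affected.

\begin{defi}
A \emph{band} of $X$ is a nondegenerate closed arc $J\subset\Sout^0$ whose points lie on homoclinic orbits, such that the time needed to reach $\Sin^0$ is continuous on $J$. Its \emph{class} is the common class of these orbits.
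\end{defi}

The holonomy along a band is a diffeomorphism $T$ from a neighbourhood of $J$ in $\Sout$ into $\Sin$, with $T(J)\subset\Sin^0$. The field $X_0$ has disjoint bands of classes $s_1,\ldots,s_k$.

\begin{lem}\label{glue}
Let $X\in\mathcal X$ have finitely many disjoint bands, and let $g_1,\ldots,g_m$ lie in the semigroup generated by their classes. Then arbitrarily close to $X$ there is a field with disjoint bands of classes $g_1,\ldots,g_m$.
\end{lem}
\begin{proof}
A band contains any number of disjoint bands of the same class. So it suffices to replace two of the bands, $J$ and $J'$ of classes $g$ and $g'$, by a band of class $gg'$ inside $J$, keeping the others.

Let $(\phi(s),0)$ and $(0,\theta(s))$ be regular parametrizations of short subarcs of $T(J)$ and $J'$. Choose smooth functions $a:\Sin\to\C$ and $b:\Sout\to\R^{n-2}$, supported near these subarcs, with
\[a(\phi(s),0)=\theta(s),\qquad b(0,\theta(s))=\phi(s).\]
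If the subarcs and supports are small, the orbits of the given bands meet the supports only at points of $T(J)$ and $J'$. For small $r>0$, compose the holonomy at $\Sin$ with $(\phi,w)\mapsto(\phi,w+ra(\phi,w))$, and at $\Sout$ with the inverse of $(z,\theta)\mapsto(z+rb(z,\theta),\theta)$.

The orbit which used to arrive at $(\phi(s),0)$ now arrives at $(\phi(s),r\theta(s))$. It crosses $B$ to $(r\phi(s),\theta(s))$, is moved onto the old orbit of $(0,\theta(s))$, and follows it to $p$. This is a band of class $gg'$. The perturbation tends to zero with $r$.
\end{proof}

\begin{lem}\label{twist}
Let $X\in\mathcal X$ have no homoclinic orbit of depth $<L$. Let $J_1,\ldots,J_m$ be disjoint bands of depth $L$ in distinct conjugacy classes $\gamma_1,\ldots,\gamma_m$, and let finitely many further bands of depth $>L$ be given. For every neighbourhood $\mathcal U$ of $X$ there are $b_1,\ldots,b_m\in\Q$ with the following property. For all integers $k_1,\ldots,k_m$, some $X'\in\mathcal U\cap\mathcal X_L$ retains the further bands and has $\eta_{X'}(\gamma_i)=b_i+k_i$ for all $i$.
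\end{lem}
\begin{proof}
Let $Z\subset\Sout^0$ be the set of points on homoclinic orbits of depth $L$. These orbits cannot break, so by Lemma \ref{compact} the set $Z$ is compact and the time needed to reach $\Sin^0$ is continuous on it. We get a holonomy
\[T=(T',T''):V=\{|z|\leq r_0\}\times O\longrightarrow\Sin\subset S^{n-3}\times\C,\]
where $O$ is a compact neighbourhood of $Z$ in $\Sout^0$. We take $V$ so small that the orbits of the further bands miss $V$, and that the orbit segments from $V$ to $T(V)$ stay in the interior of $N$ and do not return to $V$. These segments have depth $L$.

For small $r_0$, $0\leq r\leq r_0$ and $\theta\in J_i$, the map $\phi\mapsto T'(r\phi,\theta)$ is a contraction of $S^{n-3}$. Its fixed point $\phi(r,\theta)$ is smooth in $(r,\theta)$. Since $T''(0,\theta)=0$ on $J_i$, there is a smooth function $e$ with
\[r\theta-T''(r\phi(r,\theta),\theta)=r\,e(r,\theta).\]
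We may assume that $e(0,\theta)\neq0$ at some interior point $\theta$ of each $J_i$. Indeed, if $e(0,\theta)=0$, multiply $T''$ by a function which equals $1+\delta$ near $(0,\theta)$ and $1$ outside a small neighbourhood. For small $\delta\neq0$ this preserves the hypotheses and gives $e(0,\theta)=-\delta\theta$. Now shrink the $J_i$ and $r_0$ so that $e\neq0$ on the rectangles $[0,r_0]\times J_i$, and so that some open sector in $\C$ contains no real multiple of a value of $e$ on them.

\emph{The perturbation.} Choose smooth functions $\beta,\chi,\rho$ with values in $[0,1]$ as follows. The function $\beta$ on $[0,r_0]$ is $1$ near $0$ and $0$ near $r_0$. The function $\chi$ is supported in the interior of $O$ and is $1$ near $Z$. The function $\rho$ is supported in the interiors of the $J_i$ and is $1$ on subarcs $J_i'\subset J_i$. Let $c$ be a small element of the sector such that $-c$ is not in the null set $T''(\{0\}\times O)$. Given the $k_i$, let $\kappa:O\to S^1$ be smooth, equal to $1$ outside the $J'_i$, and of winding number $k_i$ on $J_i'$. For $\epsilon>0$ put
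\[f=c\,(\chi-\rho+\epsilon\rho\kappa),\qquad T_f(z,\theta)=\big(T'(z,\theta),\ T''(z,\theta)+\beta(|z|)f(\theta)\big).\]
On $J_i$ the function $f$ has no zero, equals $c$ near the ends, and winds $k_i$ times around $0$. Let $X_f$ be the field with holonomy $T_f$ obtained from the isotopy $T^{-1}T_{\lambda f}$, $\lambda\in[0,1]$. It retains the further bands.

As $\epsilon\to0$, $f$ tends to $c(\chi-\rho)$ in $C^\infty$. So we can fix $c$ first, and then choose $\epsilon$ depending on the $k_i$, in such a way that $X_f$ lies in any prescribed neighbourhood of $X$. If this neighbourhood is small, Lemma \ref{compact} shows that a homoclinic orbit of $X_f$ of depth $\leq L$ starts at a point $\theta$ with $\chi(\theta)=1$. It must satisfy $T''(0,\theta)+f(\theta)=0$. On $J_i$ this reads $f(\theta)=0$, and elsewhere it reads $T''(0,\theta)=-c$. Both are impossible, so $X_f\in\mathcal X_L$.

\emph{The count.} Let $V_i=\{|z|\leq r_0\}\times J_i$. A closed orbit of depth $\leq L$ through $(r\phi,\theta)\in V_i$ has used up its depth on reaching $T_f(r\phi,\theta)$, so it closes up when it next leaves $B$. It has class $\gamma_i$ and multiplicity one. By (\ref{passage}), these orbits correspond to the solutions of $T_f(r\phi,\theta)=(\phi,r\theta)$ with $r>0$. The first component of this equation says $\phi=\phi(r,\theta)$. The second then says that
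\[\Theta(r,\theta)=r\,e(r,\theta)-\beta(r)f(\theta)\]
vanishes. This map has no zero on the boundary of $[0,r_0]\times J_i$. It equals $-f$ for $r=0$ and $r_0e$ for $r=r_0$, and on the other two sides $e$ and $f=c$ are linearly independent over $\R$.

The Fuller index of these orbits is the fixed point index of the return map. The derivative of $\phi-T'(r\phi,\theta)$ in $\phi$ is close to the identity, so this index is the degree of $\Theta$ on the rectangle, oriented by polar coordinates. On three sides of the rectangle $\Theta$ is independent of $\epsilon$ and $\kappa$. The side $r=0$ contributes $k_i$, if $J_i$ is suitably oriented. Finally, the closed orbits which miss all $V_i$, and the vector field near them, depend only on $c$. So $\eta_{X_f}(\gamma_i)-k_i$ depends only on $c$.
\end{proof}

\section{Proof of the main theorem, Part 2}
\begin{prop}\label{local}
Let $\nu\in\widehat{\Z\Gamma}{}^-_\xi$ be such that $\Psi(\nu)$ is supported in $\Gamma_S$. Then some $X\in\mathcal X$ has no homoclinic orbits, has only nondegenerate closed orbits, and satisfies $\eta_X=\Psi(\nu)$.
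\end{prop}
\begin{proof}
Let $L_1<L_2<\ldots$ be the depths of the elements of $S$, and $L_0=0$. Let $\mathcal O_m$ be the set of $X\in\mathcal X_{L_m}$ whose closed orbits of depth $\leq L_m$ are nondegenerate and for which $\eta_X=\Psi(\nu)$ in depth $\leq L_m$. This set is open.

The semigroup $S_m=\{g\in S:\ell(g)>L_m\}$ is finitely generated, since a word in the $s_j$ of depth greater than $2L_m+\max\ell(s_j)$ splits into two words of depth greater than $L_m$. Call $X$ \emph{$m$-prepared} if it lies in $\mathcal O_m$ and has finitely many disjoint bands whose classes generate $S_m$. The field $X_0$ is $0$-prepared. We claim that an $(m-1)$-prepared field can be approximated by $m$-prepared fields. All perturbations below are taken inside $\mathcal O_{m-1}$.

By Lemma \ref{glue} we get disjoint bands, one for each of the classes $\gamma_i\in\Gamma_S$ of depth $L_m$ and one for each element of a finite generating set of $S_m$. Apply Lemma \ref{twist} with $L=L_m$, using the latter as the further bands. For each resulting field $X'$, the closed orbits of depth $\leq L_m$ form a compact set disjoint from the orbits of these bands. They correspond to periodic points of bounded period of the return map to $\Sout$. The Kupka--Smale argument \cite{abrah}, applied to this map, makes them all nondegenerate by a small perturbation away from the bands. The indices $\eta_{X'}$ do not change in depth $\leq L_m$.

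It remains to see that $b_i-\Psi(\nu)(\gamma_i)$ is an integer, for then the $k_i$ can be chosen to give $X'\in\mathcal O_m$. Take all $k_i=0$ first. Grouping the nondegenerate orbits into Euler factors as in Proposition \ref{euler} shows that $\eta_{X'}$ agrees in depth $\leq L_m$ with an element of $\mathfrak L(\W)$, that is, with $\Psi(\nu')$ for an integral $\nu'$. Now $\Psi(\nu'-\nu)$ vanishes in depth $<L_m$, and hence so does $\nu'-\nu$. Therefore $b_i-\Psi(\nu)(\gamma_i)=(\nu'-\nu)(\gamma_i)\in\Z$. This proves the claim.

In a complete metric on $\mathcal X$ we can now choose nested closed balls, with radii tending to zero, such that the $m$-th ball lies in $\mathcal O_m$ and has an $m$-prepared centre. Their common point lies in every $\mathcal O_m$.
\end{proof}

To extend $X$ over $M$ we use a Lyapunov function, as in Conley's theory of isolated invariant sets \cite{conley}.

\begin{lem}\label{extend}
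Let $X\in\mathcal X$ have no homoclinic orbits. Then there are a Morse form $\omega$ in the class $\xi$ and a transverse $\omega$-gradient $v$ such that $-v=X$ on $N$ and all closed orbits of $-v$ lie in $N$.
\end{lem}
\begin{proof}
The orbit of a point $x\in\partial N$ contains a point $x'\notin N$. Take a thin flow box around an embedded orbit segment which contains $x$ and $x'$ in its interior. A product of a transverse bump function and a function of time gives a function $F_x$, supported in the box, with $XF_x(x)<0$ and $XF_x\leq0$ except near $x'$. A finite sum of such functions is a function $F$ on $M$ with $F=0$ near $p$, $XF\leq0$ on $N$, and $XF<0$ on $\partial N$.

Perturb $F$ away from $N$ so that it is a Morse function on $M-N$, with finitely many critical points $q_i$ there. Extend $X|_N$ to $M$ so that $XF<0$ on $M-N$ except at the $q_i$, near which $X$ is the negative Euclidean gradient of $F$ in Morse coordinates. Change $\omega_0$ away from $N$ by an exact form so that it vanishes near the $q_i$. For large $\lambda$, the form $\omega=\omega_0+\lambda\,dF$ satisfies $\omega(X)<0$ except at $p$ and the $q_i$. So it is a Morse form. As $v=-X$ is a gradient of $\omega$ near the zeros and $\omega(v)>0$ elsewhere, it is an $\omega$-gradient \cite[Lm.2.3]{sch1}.

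The function $F$ does not increase along $X$, and it decreases strictly along nonconstant orbits outside $N$. So all closed orbits, and all orbits from $p$ to $p$, lie in $N$. By hypothesis, every nonconstant connecting orbit therefore has an end at some $q_i$, and it crosses a fixed small spherical shell around $q_i$. A small Kupka--Smale perturbation supported in these shells makes $v$ transverse. It preserves the inequalities for $F$ and $\omega$, and thus all the other properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $E(\nu)\in\Wf$. By Lemma \ref{support}, $\Psi(\nu)$ is supported in $\Gamma_S$ for some finitely generated $S$. Proposition \ref{local} and Lemma \ref{extend} give $(\omega,v)$ with nondegenerate closed orbits and $\eta(-v)=\Psi(\nu)$. By Theorem \ref{main}(1), $\tau(\varphi(v))=E(\nu)$.
\end{proof}

\section{Separatrices in dimension three}\label{three}
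Let $n=3$ and let $v$ be a transverse $\omega$-gradient. We call the critical points of index $0$ sinks, those of index $1$ or $2$ saddles, and those of index $3$ sources. Stable and unstable manifolds refer to $v$. An \emph{ascending line} is the curve $W^u(\tilde q)\subset\tilde M$ of a lifted critical point of index 2. Ascending lines miss the basins of the sinks.

Let $\mathcal A\subset\Lambda$ be the subring of series with $|\lambda|_s<\infty$ for all $s>0$. The definition of $\varphi=\varphi(v)$ by intersection numbers, and the proof that it is a chain map, apply to all smooth singular chains in general position with respect to the unstable manifolds; compare \cite[\S9]{sch2}. For a compact 2-chain $c$ in $\tilde M$ let $\iota(c)$ be the supremum of $|c\cdot A|$ over all ascending lines $A$.

Suppose that $c$ has bounded diameter and maximal height $h$. By Lemma \ref{diameter}, the part of an ascending line at most $d$ above its critical point is covered by $O(1+d)$ sets of bounded diameter. Each of them meets a bounded number of translates of $c$. So $c$ meets $O(1+d)$ ascending lines $W^u(\tilde q)$ with $\tilde f(\tilde q)\geq h-d$, and none with $\tilde f(\tilde q)>h$. Hence the coordinates of $\varphi(c)$ satisfy
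\begin{equation}\label{count}
|\varphi(c)|_s\leq C_s\,\iota(c)\,e^{sh}\qquad\text{for all }s>0.
\end{equation}

A compact immersed arc is \emph{oblique} if it misses the critical points and is nowhere tangent to $v$. A family of oblique arcs is \emph{bounded} if it consists of subarcs of a $C^1$-compact family of oblique arcs in $M$, or of their lifts. All auxiliary arcs and chains below are taken in general position. This needs only $C^2$-small changes, which do not affect the estimates.

\begin{lem}\label{box}
\begin{enumerate}
\item Fix a flow box $V\cong D^2\times[0,1]$ in $M$, a bounded family and a number $m$. Then $\iota$ is bounded on the 2-chains in lifts of $V$ whose boundary consists of at most $m$ arcs, each a piece of trajectory or a member of the family.
\item Let $c$ be a compact 2-chain missing the saddles and sources. If $\partial c$ consists of finitely many arcs, each a piece of trajectory, oblique, or contained in the basin of a sink, then $\iota(c)<\infty$.
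\end{enumerate}
\end{lem}
\begin{proof}
An ascending line meets a lift of $V$ in a bounded number of segments $\{y\}\times[0,1]$, since each of them changes the height by a definite amount. The intersection number of $c$ with such a segment is, up to sign, the winding number around $y$ of the projection of $\partial c$ to $D^2$. A piece of trajectory projects to a point. A member of the family projects to a union of boundedly many arcs which are graphs over line segments, and each graph contributes an angle of at most $2\pi$. This gives (1).

For (2), subdivide $c$ so finely that every simplex lies in the basin of a sink or in a flow box. By general position the new edges of the latter simplices are oblique. Now apply (1).
\end{proof}

Near a saddle choose coordinates $(z,w)\in\C\times\R$ in which the two local invariant manifolds are $\{w=0\}$ and $\{z=0\}$. The linearization of a gradient is diagonalizable over $\R$. So, after dividing $v$ or $-v$ by a positive function, the flow becomes
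\begin{equation}\label{ode}
\dot w=w,\qquad\dot z=-{\rm diag}(\lambda_1,\lambda_2)\,z+R(z,w),
\end{equation}
with $\lambda_i>0$, $R(0,w)=0$ and $|D_zR|\leq C(|z|+|w|)$. Choose $\epsilon$ such that $|z|$ decreases exponentially in $\{|z|,|w|\leq2\epsilon\}$. We call $B=\{|z|,|w|\leq\epsilon\}$ a \emph{saddle box}. A \emph{crossing} of $B$ is either the axis $z=0$ or a piece of trajectory in $B$ from the side $|z|=\epsilon$ to one of the discs $|w|=\epsilon$. Every crossing is a graph over an interval of the $w$-axis. Between two crossings a trajectory leaves the larger box, so its height changes by a definite amount.

\begin{lem}\label{saddle}
Let $\alpha$ be a crossing of a lifted saddle box $B$ which misses all ascending lines. Then $\alpha=\mu+\partial c$, where $\mu\subset\partial B$ consists of at most three arcs from a fixed bounded family, $c\subset B$, and $\iota(c)$ is bounded independently of $\alpha$.
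\end{lem}
\begin{proof}
Join the ends of $\alpha$ by straight segments in the discs $|w|=\epsilon$ and a segment on the side which is straight in the coordinates $(\arg z,w)$ and turns by at most $2\pi$. The flow is transverse to these faces, so such segments form a bounded family. Let $c\subset B$ be any chain with boundary $\alpha-\mu$.

By transversality an ascending line meets $B$ only in crossings, and their number is bounded. Let $\beta$ be one of them, given by $z=b(w)$. If $\beta$ is not the axis, extend $b$ continuously to $[-\epsilon,\epsilon]$ by moving radially outward from the point where $\beta$ meets the side. Then $\beta$ is the zero set of $z-b(w)$ in $B$. So $2\pi\,c\cdot\beta$ is, up to sign, the change of $\vartheta=\arg(z-b(w))$ along $\partial c$.

Each arc of $\partial c$ is monotone in $w$. On the part where $|b(w)|>\epsilon$, the vector $z-b(w)$ stays in a half plane. On a segment in a disc $|w|=\epsilon$, the angle $\vartheta$ changes by at most $\pi$. On the side, where $|b(w)|\leq\epsilon$, it differs from $\arg z$ by at most $\pi/2$.

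There remains the part of $\alpha$, given by $z=a(w)$, over the interval common to $\alpha$ and $\beta$. This interval does not contain $0$, so we can use the time $t=\log|w|$ on both crossings. By (\ref{ode}),
\[\dot\vartheta=\tfrac12(\lambda_1-\lambda_2)\sin2\vartheta+O(|a|+|b|+|w|).\]
The error term has bounded integral, since $|a|$ and $|b|$ decrease exponentially and $|w|=e^t\leq\epsilon$. To move by $\pi$ in either direction, $\vartheta$ has to traverse intervals of total length at least $\pi/2$ on which the first term vanishes or has the opposite sign. This uses at least $\pi/2$ of the integral of the absolute error. So the change of $\vartheta$ is bounded.
\end{proof}

Choose small balls around the sinks which trajectories of $-v$ cannot leave, and small balls around the sources which they cannot enter. Let $M_0$ be the complement of the interiors of these balls and of the saddle boxes. Cover $M_0$ by the interiors of finitely many flow boxes. Choose a triangulation in general position which is much finer than this cover and has the sinks among its vertices. We may assume that the 2-skeleton misses the saddles and sources, and that every edge is oblique or lies in the basin of a sink. By Lemma \ref{box}(2) and (\ref{count}), $\varphi_2$ has entries in $\mathcal A$.

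For each basis vertex $x\in\tilde M$ which is not a sink, let $D_x$ be its forward trajectory under $-v$. For each basis critical point $p$ of index 1, let $D_p=W^s(p)$. If an end of one of these curves converges to a sink, we add the sink. By general position and transversality no end converges to a saddle, and the curves miss the ascending lines. Let $\mathcal D$ be the finite set of these curves, regarded as possibly infinite 1-chains. With suitable orientations,
\begin{equation}\label{curves}
\varphi(D_x)=0,\qquad\varphi(D_p)=p,
\end{equation}
and $\partial D_x+x$ and $\partial D_p$ are finite sums of sinks with signs.

\begin{prop}\label{straight}
Every $D\in\mathcal D$ can be written as $D=e_D+\partial c_D$. Here $e_D$ is a simplicial 1-chain, $c_D$ is a sum of compact 2-chains with finitely many above any height, and $e_D$ and $\varphi(c_D)$ have coordinates in $\mathcal A$.
\end{prop}
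\begin{proof}
Replace every crossing in $D$ by the path $\mu$ of Lemma \ref{saddle}. The new path consists of a compact part, which misses the saddles and sources, and at most two infinite rays in $M_0$. Cut the rays into short arcs, each a piece of trajectory or a member of a fixed bounded family. While the height drops by $d$, the length of $D$ in $M_0$ and the number of crossings are $O(1+d)$. So we can arrange that the $i$-th arc of a ray lies below height $C-i/C$. The same holds for the $i$-th crossing.

Join each cut point to a vertex of a simplex containing it, by a straight horizontal segment and a vertical segment in one of the flow boxes. For each short arc, join the two resulting vertices by an embedded edge path in the union of the simplices meeting the arc. We obtain a loop which lies in one of the flow boxes and consists of boundedly many arcs as in Lemma \ref{box}(1). It bounds a chain in that box with bounded $\iota$.

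Close up the compact part in the same way, by an arbitrary edge path. The complement of the saddles and sources in $\tilde M$ is simply connected, so this loop bounds a chain as in Lemma \ref{box}(2).

Let $e_D$ be the sum of the edge paths, and $c_D$ the sum of all the 2-chains, including those from Lemma \ref{saddle}. The summands have bounded diameter, a bounded number of edges or bounded $\iota$, and their heights decrease at least linearly. The claim follows from (\ref{count}) by summing geometric series.
\end{proof}

\section{Proof of the main theorem, Part 3}
Let $K_j=(\Lambda\otimes C^\Delta_{j-1}(\tilde M))\oplus C_j(\omega,v)$ be the mapping cone of $\varphi$, with $d(a,b)=(-\partial a,\varphi a+\partial b)$. It is a contractible based complex.

\begin{prop}\label{cone}
Let $n\leq3$. For a suitable triangulation, every differential of $K_\ast$ has the form $Y'(I-Y)^{-1}$, where $Y'$ has entries in $\mathcal A$ and $Y$ has entries in $\mathcal A\cap I_1$.
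\end{prop}
\begin{proof}
The maps $\varphi_0$ and $\varphi_n$ have entries in $\Z G$. So do the Novikov differentials $\partial_1$ and $\partial_n$, since they count one-dimensional separatrices. This settles $n=1$. For $n=2$, take edges which miss the critical points and cut them into arcs in flow boxes. Such an arc has intersection number $0$ or $\pm1$ with each flow segment of its box. The argument for (\ref{count}) then shows that $\varphi_1$ has entries in $\mathcal A$.

For $n=3$ use the triangulation of Section \ref{three}. All differentials except possibly $d_2:K_2\to K_1$ have entries in $\mathcal A$. For $D\in\mathcal D$ let $u_D=(e_D,\varphi(c_D))\in K_2$. By Proposition \ref{straight} its coordinates lie in $\mathcal A$, and
\[d_2u_D=(-\partial D,\varphi(D)),\]
which has coordinates in $\Z G$. The map $d_1$ takes the span of the sink vertices isomorphically onto $K_0$. So the projection of $K_1$ which forgets the sink vertices maps $\ker d_1$ isomorphically onto the span of the other basis elements. By (\ref{curves}) it takes the $d_2u_D$ to these basis elements. Hence the $d_2u_D$ form a basis of $\ker d_1$.

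By exactness, the $u_D$ and the image of $d_3$ generate $K_2$. They define a surjection $P:\Lambda^{\mathcal D}\oplus K_3\to K_2$ with entries in $\mathcal A$, such that $d_2P$ has entries in $\Z G$. Truncating a right inverse of $P$ at large depth gives a matrix $Q$ over $\Z G$ with $PQ=I-Y$, where $Y$ has entries in $\mathcal A\cap I_1$. Then $d_2=(d_2P)Q(I-Y)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $\mathcal E\subset\Lambda$ be the subring of series of exponential growth. If $Y$ has entries in $\mathcal E\cap I_1$, then $|Y|_s\to0$ as $s\to\infty$, so $(I-Y)^{-1}$ has entries in $\mathcal E$. By Proposition \ref{cone}, the complex $K_\ast$ is defined over $\mathcal E$. This proves the statement about incidence coefficients.

Let $\delta'$ be a deep truncation of a chain contraction of $K_\ast$. Then $d\delta'+\delta'd=I-Y$ is a chain map with $Y$ over $\mathcal E\cap I_1$, and $\delta=\delta'(I-Y)^{-1}$ is a contraction over $\mathcal E$. The torsion is represented by $T=d+\delta:K_{\rm odd}\to K_{\rm even}$, a matrix over $\mathcal E$. If $T'$ is a deep truncation of $T^{-1}$, then $T^{-1}=T'(TT')^{-1}$ also has entries in $\mathcal E$. The depth has a positive lower bound on the support of $\eta(-v)$. So (\ref{schuetz}) and (\ref{logformula}) show that $\eta(-v)$ has exponential growth.

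Finally, let $\ell(g)>0$ and $\nu=\sum_{m\geq1}m!\,\{g^m\}$. Then $E(\nu)\in\Wf$, but $\Psi(\nu)(\{g^m\})\geq m!$. So $E(\nu)$ is not the torsion of any $(\omega,v)$.
\end{proof}

\section{Consequences for the zeta function}
\begin{proof}[Proof of Corollary \ref{circle}]
Apply $g\mapsto t^{\ell(g)}$ and take the determinant. By Theorem \ref{main}(1), this sends $\tau(\varphi(v))$ to $\prod_\gamma(1-t^{\ell(\gamma)})^{-\nu(-v)(\gamma)}=\zeta_L$, modulo the units $\pm t^j$.

Let $n\geq4$, $u\in1+t\Z[[t]]$ and $\ell(g)=1$. The element $\tau(u(g))$ lies in $\Wf$, and a gradient realizing it has $\zeta_L=u$. If the homology over $\Q((t))$ vanishes, then $u$ is, up to $\pm t^j$, the quotient of the torsions of the Novikov complex and the simplicial complex. The torsion of a based acyclic complex lies in any subfield containing the entries of its differentials. Convergent Laurent series form such a subfield if all incidence coefficients converge. So for $u=\sum_{m\geq0}m!\,t^m$ some incidence coefficient diverges.

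Let $n\leq3$. Elements of $\mathcal A$ map to series which converge for $0<|t|<1$. By Proposition \ref{cone} the image of $K_\ast$ is defined over the field of meromorphic functions on the unit disc. This field then contains the incidence coefficients and the torsion $\zeta_L$.
\end{proof}

We can also recover the integral zeta function from the eta function explicitly.

\begin{coro}
For every transverse $\omega$-gradient $v$, with $\nu=\Psi^{-1}(\eta(-v))$,
\[\zeta(-v)=\sum_\gamma\nu(\gamma)\sum_{m\geq1}[g_\gamma^{m-1}\otimes g_\gamma]\in\widehat{H\!H}_1(\Z G)_\xi.\]
\end{coro}
\begin{proof}
The homomorphism $\mathfrak{DT}$ is continuous and sends $\tau(1-g)$ to $-\sum_m[g^{m-1}\otimes g]$, see \cite[\S7, \S10]{sch2}. Apply it to $\tau(\varphi(v))=E(\nu)$ and use (\ref{schuetz}).
\end{proof}

Thus the torsion, the zeta function and the eta function determine one another. We have not determined the exact set of torsions for $n=3$, or the set obtained when the form $\omega$ is fixed. The gradients in Theorem \ref{main}(2) are smooth but specially constructed, so they do not decide the generic or analytic versions of Novikov's conjecture for $n\geq4$.

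\end{document}
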